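\documentclass[11pt]{amsart}
\usepackage[top=3.5cm, bottom=3.5cm, left=2.5cm, right=2.5cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Aut}{\mathrm{Aut}}
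\newcommand{\diam}{\operatorname{diam}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\title[First-order transitions for spread-out models]{First-order phase transitions for spread-out models on transitive graphs of polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a vertex-transitive graph of superlinear polynomial growth, and form $G_r$ by joining all pairs of vertices at distance at most $r$. For every real $q\ge1$ we find the asymptotics, as $r\to\infty$, of the critical probability of the random-cluster model on $G_r$. The case $q=1$ is a theorem of Spanos and Tointon. For every $q>2$ we show that the transition is of first order once $r$ is large. At criticality the wired measure has an infinite cluster of density $\frac{q-2}{q-1}+o(1)$, while connection probabilities under the free measure decay exponentially.

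We deduce this from a general theorem: a spread-out attraction produces the van der Waals gap in the possible densities, at finite range, in every invariant spin system satisfying the FKG lattice condition. The other interactions are arbitrary, and no symmetry between the phases is assumed.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
A model of statistical mechanics in which each site interacts weakly with many others is expected to behave as it does on the complete graph. For Bernoulli bond percolation this is made precise by the spread-out limit. Let $G=(V,E)$ be a connected, locally finite transitive graph with distance $d$, and write $\beta_G(r)$ for the size of a ball of radius $r$. For $r\in\N$, let $G_r$ be the graph on $V$ in which $x$ and $y$ are adjacent when $0<d(x,y)\le r$. Say that $G$ has \emph{superlinear polynomial growth} if $\beta_G(r)/r\to\infty$ and $\beta_G$ is bounded by a polynomial. Spanos and Tointon \cite{ST} proved that every such graph satisfies
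\begin{equation}\label{eq:ST}
p_c(G_r)=\frac{1+o(1)}{\beta_G(r)}
\end{equation}
as $r\to\infty$, extending results of Penrose \cite{Pen} and Bollob\'as, Janson and Riordan \cite{BJR} for $\Z^d$. Hartarsky, Severo and Teixeira \cite{HST} have since shown that $p_c$ is at most a universal constant over the degree on every transitive graph of superlinear growth, as conjectured by Easo and Hutchcroft \cite{EH}.

In this paper we treat the \emph{random-cluster model}, in which a percolation configuration is weighted by a factor $q\ge1$ for each cluster. It is Bernoulli percolation when $q=1$, and represents the Ising and Potts models when $q$ is a larger integer. Here the complete graph predicts not only the location of the phase transition but also a change in its nature. Bollob\'as, Grimmett and Janson \cite{BGJ} showed that on $K_n$ with edge parameter $\lambda/n$ the giant cluster appears at
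\[
\lambda_c(q)=\begin{cases}q&\text{if }1\le q\le2,\\[2pt] \dfrac{2(q-1)}{q-2}\log(q-1)&\text{if }q>2,\end{cases}
\]
and that for $q>2$ its density jumps there from $0$ to $(q-2)/(q-1)$.

We show that this picture holds on $G_r$, and that the jump is a true discontinuity at finite $r$. Write $\phi^0_p$ and $\phi^1_p$ for the free and wired random-cluster measures on $G_r$ with parameters $p$ and $q$. Fix a vertex $o$, and put $\theta(p)=\phi^1_p(o\leftrightarrow\infty)$ and $p_c=p_c(G_r,q)=\inf\{p:\theta(p)>0\}$.

\begin{theorem}\label{thm:main}
Let $G$ be a transitive graph with superlinear polynomial growth, and let $q\ge1$ be real. Then
\begin{equation}\label{eq:pc}
p_c(G_r,q)=\frac{\lambda_c(q)+o(1)}{\beta_G(r)}
\end{equation}
as $r\to\infty$. If $q>2$ then, in addition,
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\theta(p_c)=\dfrac{q-2}{q-1}+o(1)$, and
\item for all large $r$ there are $C,c>0$ such that $\phi^0_{p_c}(o\leftrightarrow x)\le Ce^{-c\,d(o,x)}$ for every $x\in V$.
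\end{enumerate}
\end{theorem}

Thus an ordered and a disordered phase coexist at the critical point. Superlinear growth is necessary, since otherwise $p_c=1$. For $q\le2$, the estimate \eqref{eq:pc} is a short deduction from \eqref{eq:ST}; the content of the theorem is the case $q>2$.

On $\Z^2$ the nearest-neighbour transition is continuous for $1\le q\le4$ \cite{DST} and discontinuous for $q>4$ \cite{DGHMT}. For each $q\in(2,4]$, Theorem~\ref{thm:main} therefore shows that the order of the transition changes when the range is increased. On $\Z^d$, discontinuity for large $q$ goes back to \cite{KoS,LMMRS}. For \emph{integer} $q\ge3$, Kesten and Schonmann \cite{KeS} located the critical point as $d\to\infty$. A first-order transition was then proved in high dimensions by Biskup and Chayes \cite{BC}, and for certain infinite-range couplings by Biskup, Chayes and Crawford \cite{BCC}. These last two works rest on reflection positivity, which is unavailable for the couplings considered here and fails for non-integer $q$ \cite{Bis}. The closest earlier result is that of Gobron and Merola \cite{GM}. For integer $q\ge3$ and smooth radial couplings of large finite range on $\Z^d$, they use Pirogov--Sinai theory to find a temperature at which $q+1$ Gibbs states coexist. Theorem~\ref{thm:main} allows every real $q>2$ and every transitive graph of superlinear polynomial growth, and identifies the point of coexistence with $p_c$.

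\medskip

The theorem is a consequence of a general result, Theorem~\ref{thm:gap}, which belongs to the van der Waals theory of condensation. Lebowitz and Penrose \cite{LP} showed that adding a weak attraction of range $r$ to a reference system creates a phase transition in the limit $r\to\infty$. Whether the transition is present for finite $r$ is a much harder question. It has been answered for the Ising model using spin-flip symmetry \cite{CP,BZ}, and for particular models without symmetry by Pirogov--Sinai theory \cite{LMP,GM}. We answer it for \emph{every} invariant reference system satisfying the FKG lattice condition, with a threshold on $r$ that does not depend on that system. The proof uses neither reflection positivity nor cluster expansions. Instead we take many translated copies of a configuration and sort them.

\subsection{Organization of the paper}
Section~\ref{sec:setting} states the general theorem and outlines the proofs. Section~\ref{sec:prelim} collects the geometric facts that we need. In Section~\ref{sec:sort} we derive the two inequalities that come from sorting, and in Section~\ref{sec:peierls} we combine them in a Peierls argument to prove Theorem~\ref{thm:gap}. Theorem~\ref{thm:main} is deduced in Section~\ref{sec:rc}.

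\section{Main result and setting}\label{sec:setting}
From now on $G$ is a transitive graph with superlinear polynomial growth, and $\Gamma$ is a closed transitive subgroup of $\Aut(G)$. The words \emph{invariant} and \emph{ergodic} refer to $\Gamma$. Let $D=\beta_G(r)-1$ be the degree of $G_r$, and let $P$ be the transition matrix of simple random walk on $G_r$. For a configuration $\sigma\in\{0,1\}^V$, the \emph{local density} is $\rho=P\sigma$. For a finite set $\Lambda$, let $e_\Lambda(\sigma)$ be the number of edges of $G_r$ inside $\Lambda$ with $\sigma=1$ at both ends.

A function $W\ge0$ on $\{0,1\}^\Lambda$ is \emph{log-supermodular} if it satisfies the FKG lattice condition $W(\sigma\vee\sigma')W(\sigma\wedge\sigma')\ge W(\sigma)W(\sigma')$.

\begin{definition}
Let $a\ge0$. A probability measure $\mu$ on $\{0,1\}^V$ is \emph{$a$-attractive at scale $r$} if, for every finite $\Lambda\subset V$, the function
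\[
\sigma\mapsto\mu|_\Lambda(\sigma)\exp\Bigl(-\frac aD\,e_\Lambda(\sigma)\Bigr)
\]
is log-supermodular, where $\mu|_\Lambda$ is the marginal of $\mu$ on $\Lambda$.
\end{definition}

Informally, $\mu$ is a spread-out Ising model with arbitrary further attractive interactions. An $a$-attractive measure is $a'$-attractive for every $a'<a$.

The free energy of the corresponding model on the complete graph is governed by
\[
\Phi(m)=\frac a2\Bigl(m-\frac12\Bigr)^2-m\log m-(1-m)\log(1-m),\qquad m\in[0,1].
\]
For $a>4$ this function has exactly two maximizers $m_-<\frac12<m_+=1-m_-$. They are the solutions other than $\frac12$ of $\log\frac m{1-m}=a(m-\frac12)$, and $m_+=m_+(a)$ is continuous and strictly increasing in $a$.

\begin{theorem}\label{thm:gap}
Let $a>4$ and $\eps>0$. There exists $r_0=r_0(G,a,\eps)$ such that if $r\ge r_0$, and $\mu$ is invariant, ergodic and $a$-attractive at scale $r$, then
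\[
\E(\rho_o-m_-)_+\le\eps\qquad\text{or}\qquad\E(m_+-\rho_o)_+\le\eps.
\]
In particular, the density $\E\sigma_o$ does not lie in $(m_-+\eps,m_+-\eps)$.
\end{theorem}

The interval cannot be enlarged, because the two extremal states of the spread-out Ising model have densities in $[m_-,m_+]$ by the classical mean-field bound. As a first application we obtain condensation in all attractive lattice gases.

\begin{corollary}\label{cor:gas}
Let $a>4$, $\eps>0$ and $r\ge r_0(G,a,\eps)$. Let $(\Psi_A)$ be any invariant finite-range interaction such that each $e^{\Psi_A}$ is log-supermodular. Then for some $h\in\R$ the lattice gas with formal weight
\[
\exp\Bigl(\sum_A\Psi_A(\sigma)+\frac aD\sum_{xy\in E(G_r)}\sigma_x\sigma_y+h\sum_x\sigma_x\Bigr)
\]
has an invariant Gibbs state of density at most $m_-+\eps$ and another of density at least $m_+-\eps$.
\end{corollary}

There are three stages in the proof of Theorem~\ref{thm:main}.

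\subsection{Reduction to attractive measures}
Colour the infinite clusters red, and each finite cluster red with probability $1/q$. This device is from \cite{BGJ}. For $q\ge2$ the red set satisfies the lattice condition, as shown by H\"aggstr\"om \cite{Hag}, and Bencs, Borb\'enyi and Csikv\'ari \cite{BBC} approximate its law by an Ising model in a field. We use an exact form of this comparison: the red set is $a$-attractive for an explicit $a$. At $\lambda_c(q)$ one has $m_-=1/q$ and $m_+=(q-1)/q$. Since the red set has density $\frac1q+(1-\frac1q)\theta$, Theorem~\ref{thm:gap} forces $\theta$ to jump. Deducing a jump from a forbidden range of densities is the strategy of \cite{KoS,BC}.

\subsection{Sorting translated copies}
A Peierls argument needs an upper bound on the probability of a given interface. Without a symmetry exchanging the phases, one cannot erase the interface by flipping its interior. We take instead one configuration for each of many translates of the interface, and sort them, site by site, into a decreasing sequence. By the lattice condition, sorting does not decrease the total weight. Each edge is crossed about equally often in each direction by the translates, so sorting cancels the interfaces and gains their energy. An inequality of Rinott and Saks \cite{RS} and Aharoni and Keich \cite{AK} turns this into a bound on probabilities. That inequality was used by Ruozzi \cite{Ruo} to compare partition functions of a graph and its covers.

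\subsection{The Peierls argument}
An interface need not be sharp: the density could pass through a wide plateau at an intermediate value. A second use of sorting shows that such plateaux are also unlikely. We then show that every contour contains either a sharp interface or a plateau, which can be described at a cost negligible compared with its energy. Coarse-graining of this kind is standard for long-range models \cite{CP,BZ,LMP}.

\begin{remark}
We do not treat graphs of superpolynomial growth. The sorting inequalities rely on amenability. The Peierls argument uses polynomial growth more seriously, both to count contours and to cut them off.
\end{remark}

\section{Preliminaries on transitive graphs of polynomial growth}\label{sec:prelim}
Constants $c,C>0$ may depend on $G$ and on parameters fixed before $r$, and constants $C_r$ may also depend on $r$. The notation $o(1)$ refers to $r\to\infty$, uniformly in the measures, levels and sets under consideration. We always assume that $r$ is large. Distances and balls $B(x,n)$ are taken in $G$, whereas \emph{components}, \emph{edges} and \emph{diameters} are taken in $G_r$ unless we say otherwise. For $S\subset V$ we write $B(S,n)=\bigcup_{x\in S}B(x,n)$.

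\subsection{Large-scale geometry}
By the theorems of Trofimov \cite{Tro} and Gromov \cite{Gro}, $G$ is quasi-isometric to a finitely generated nilpotent group that is not virtually cyclic. Hence $\beta_G(n)\asymp n^\kappa$ for an integer $\kappa\ge2$. Moreover, $G$ has one end, and its cycle space over $\mathbb F_2$ is generated by cycles of bounded length. Consequently $G_r$ has one end, and its cycle space is generated by triangles when $r$ is large.

Tessera's theorem on spheres in doubling spaces \cite[Theorem 4]{Tes}, applied to the graphs $G_m$ as in the last section of \cite{ST}, gives $\alpha>0$ such that
\begin{equation}\label{eq:annulus}
\beta_G(n+m)-\beta_G(n)\le C(m/n)^\alpha\beta_G(n)\qquad(1\le m\le n).
\end{equation}
In particular $G$ is amenable, so $\Gamma$ is unimodular \cite{SW}. That is, $\sum_xF(o,x)=\sum_xF(x,o)$ for every diagonally invariant $F$ with $F(o,\cdot)$ finitely supported.

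\subsection{Pixels}
Set
\[
s=\lfloor r/\log r\rfloor,\qquad s_0=\lfloor r(\log r)^{-1-2/\alpha}\rfloor,\qquad R=\lfloor r\log^2r\rfloor.
\]
Let $\pi_x$ be the uniform probability measure on $B(x,s)$, and put $u_x=\sum_y\pi_x(y)\sigma_y$. Write $x\approx y$ if $0<d(x,y)\le r-2s$. By \eqref{eq:annulus}, each vertex $x$ has $(1-o(1))D$ vertices $y\approx x$, and for every $\sigma$ we have
\begin{equation}\label{eq:smooth}
\|\rho-Pu\|_\infty=o(1),\qquad |u_x-u_y|\le C(\log r)^{-2}\quad\text{if }d(x,y)\le s_0.
\end{equation}

Fix a maximal set of \emph{centres} at pairwise distances greater than $s_0$. Let $\bar x$ be the centre nearest to $x$, with ties broken by a fixed order. A \emph{pixel} is a fibre of the map $x\mapsto\bar x$. It contains a ball of radius $\lfloor s_0/2\rfloor$ and lies in a ball of radius $s_0$. Thus a ball of radius $20R$ meets at most $(\log r)^C$ pixels. By \eqref{eq:annulus},
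\begin{equation}\label{eq:delta}
\delta:=\sup_x\|P(x,\cdot)-P(\bar x,\cdot)\|_1=o(1).
\end{equation}
For $S\subset V$ put $S^\square=\{x:\bar x\in S\}$. For finite $U\subset V$ put $b(U)=\sum_{x\in U}P(x,V\setminus U)$, so that $Db(U)$ is the number of edges leaving $U$.

\subsection{Equidistributed translates}
\begin{lemma}\label{lem:equi}
Let $\psi_1,\dots,\psi_j$ be finitely supported functions on $V$, and let $\gamma>0$. For every sufficiently large ball $\Lambda$ there are $M\in\N$ and a multiset $\cF$ of $M|\Lambda|$ elements of $\Gamma$ such that, for each $i$,
\[
\Bigl\|\sum_{g\in\cF}\psi_i\circ g^{-1}-M\Bigl(\sum_x\psi_i(x)\Bigr)\one_\Lambda\Bigr\|_1\le\gamma|\cF|.
\]
\end{lemma}
\begin{proof}
For $z\in V$, let $g_z$ be a Haar-random element of the compact coset $\{g\in\Gamma:go=z\}$. The function $(z,x)\mapsto\E\psi_i(g_z^{-1}x)$ is diagonally invariant. Its sum over $x$ is $\sum\psi_i$, and hence so is its sum over $z$. Let $\cF$ consist of $M$ independent copies of $g_z$ for each $z\in\Lambda$. The mean of $\sum_g\psi_i\circ g^{-1}$ agrees with $M(\sum\psi_i)\one_\Lambda$ except within bounded distance of the boundary of $\Lambda$. At each vertex its standard deviation is $O(\sqrt M)$. The claim follows from \eqref{eq:annulus} on taking $\Lambda$ and $M$ large.
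\end{proof}

\subsection{Contours}
Let $f:V\to\{0,1\}$, and call an edge \emph{bichromatic} if $f$ differs at its ends. Say that $\cB\subset V$ \emph{shields} $f$ if it contains the ends of every bichromatic edge and all their neighbours in $G_r$. The following parity argument is standard; compare \cite{Tim}.

\begin{lemma}\label{lem:cut}
Suppose that $\cB$ shields $f$, and let $K$ be a component of $\cB$. There is a set $A\subset V$ with $A\cap K=\{f=1\}\cap K$ whose edge boundary consists exactly of the bichromatic edges in $K$. If there are finitely many such edges then $A$ is finite or cofinite.
\end{lemma}
\begin{proof}
A triangle containing a bichromatic edge of $K$ lies in $K$, and so contains an even number of such edges. These edges therefore meet every cycle evenly, and form the edge boundary of a set $A$. As $K$ is connected, either $A$ or its complement agrees with $\{f=1\}$ on $K$. The last assertion holds because $G_r$ has one end.
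\end{proof}

For a finite connected set $K$, let $\hat K$ be the union of $K$ and the finite components of $V\setminus K$. Every vertex lies on a bi-infinite geodesic of $G_r$. If $x\in\hat K$ then both halves of such a geodesic through $x$ meet $K$, and they do so within $\diam K$ steps of $x$. In particular $\diam\hat K\le3\diam K$. A vertex is \emph{covered} if it lies in $\hat K$ for some component $K$ of $\cB$.

\begin{lemma}\label{lem:fill}
Suppose that $\cB$ shields $f$, that all its components $K$ are finite, and that each vertex lies in only finitely many of the sets $\hat K$. Then:
\begin{enumerate}[label=\textup{(\roman*)}]
\item every path of covered vertices lies in a single set $\hat K$;
\item there are uncovered vertices, and $f$ is constant on them.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\hat K$ be maximal among the sets containing the first vertex of the path. Suppose that the path leaves $\hat K$, arriving at $z$. Then $z$ is adjacent to $K$, so $z\notin\cB$, and $z$ lies in a finite component of $V\setminus K'$ for some component $K'$. We cannot have $K'\subset\hat K$, since $z$ is joined to infinity off $\hat K$. Hence $K'$ is disjoint from the connected set $\hat K\cup\{z\}$, which therefore lies in $\hat K'$. This contradicts maximality and proves (i).

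By (i), every infinite self-avoiding path contains an uncovered vertex. For each $K$, two uncovered vertices are joined off $K$, so they lie on the same side of the cut given by Lemma~\ref{lem:cut}. A fixed path between them thus contains an even number of bichromatic edges from each $K$, and (ii) follows.
\end{proof}

\subsection{Maximal states}\label{sec:maximal}
We use two classical facts: log-supermodular measures are positively associated \cite{FKG}, and sums of a log-supermodular function over some of its variables are log-supermodular \cite{AD}.

Let $(\mu_\Lambda)$ be an equivariant family of positive log-supermodular probability measures on $\{0,1\}^\Lambda$, for finite $\Lambda$, extended by $\sigma=1$ off $\Lambda$. Suppose that for $\Lambda\subset\Lambda'$ the measure $\mu_\Lambda$ is $\mu_{\Lambda'}$ conditioned on $\sigma=1$ off $\Lambda$. Then $\mu_\Lambda$ decreases to an invariant measure $\mu$. If $\varphi,\psi\ge0$ are increasing local functions, $\varphi$ depends only on $\Lambda$ and $\psi$ only on its complement, then
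\[
\mu(\varphi)\mu(\psi)\le\mu(\varphi\psi)\le\mu_\Lambda(\varphi)\mu(\psi).
\]
Hence $\mu$ is mixing, and in particular ergodic. If each $\mu_\Lambda e^{-ae_\Lambda/D}$ is log-supermodular then $\mu$ is $a$-attractive, by the second fact above.

\section{Sorting translated copies}\label{sec:sort}
In this section $\mu$ is invariant and $a$-attractive at scale $r$. Given configurations $\xi^1,\dots,\xi^N$, their \emph{sorted} sequence $\xi^{[1]}\ge\dots\ge\xi^{[N]}$ is defined by setting $\xi^{[j]}_x=1$ if and only if $\sum_i\xi^i_x\ge j$.

\begin{theorem}[Rinott--Saks \cite{RS}, Aharoni--Keich \cite{AK}]\label{thm:RS}
Let $f_1,\dots,f_N,g_1,\dots,g_N$ be non-negative functions on $\{0,1\}^\Lambda$, with $\Lambda$ finite. If $\prod_if_i(\xi^i)\le\prod_jg_j(\xi^{[j]})$ for all $\xi^1,\dots,\xi^N$, then $\prod_i\sum_\xi f_i(\xi)\le\prod_j\sum_\xi g_j(\xi)$.
\end{theorem}

For a family of configurations $(\xi^g)_{g\in\cF}$ and vertices $x,y$, define
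\begin{align*}
\chi_{xy}&=\min\bigl\{\#\{g:\xi^g_x>\xi^g_y\},\ \#\{g:\xi^g_x<\xi^g_y\}\bigr\}\\
&=\min\Bigl\{\sum_g\xi^g_x,\sum_g\xi^g_y\Bigr\}-\sum_g\xi^g_x\xi^g_y.
\end{align*}

\begin{lemma}\label{lem:sort}
Let $h\ge0$ be a local function, $\cF$ a finite multiset in $\Gamma$, and $\Delta\in\R$. Suppose that there is a finite set of edges such that, for every family $(\xi^g)_{g\in\cF}$,
\[
\prod_{g\in\cF}h(g^{-1}\xi^g)\le\exp\Bigl(\Delta+\frac aD\sum_{xy}\chi_{xy}\Bigr),
\]
the sum being over that set. Then $(\E h)^{|\cF|}\le e^\Delta$.
\end{lemma}
\begin{proof}
Take a finite set $\Lambda$ containing all the vertices involved, and write $\mu|_\Lambda=We^{ae_\Lambda/D}$. Sorting can be carried out by repeatedly replacing two configurations by their maximum and minimum, so it does not decrease $\prod_gW(\xi^g)$. It increases $\sum_g\xi^g_x\xi^g_y$ by exactly $\chi_{xy}\ge0$. Therefore
\[
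\prod_gh(g^{-1}\xi^g)\,\mu|_\Lambda(\xi^g)\le e^\Delta\prod_j\mu|_\Lambda(\xi^{[j]}).
\]
Now apply Theorem~\ref{thm:RS} and the invariance of $\mu$.
\end{proof}

\subsection{Sharp interfaces}
Let $A\subset V$ be finite or cofinite, and let $t\in\R$ and $\zeta>0$. A \emph{boundary pair} is an ordered pair $(x,y)$ with $x\in A$, $y\notin A$ and $x\approx y$. Call it
\begin{itemize}
\item \emph{steep} if $u_x\le t-2\zeta$ and $u_y\ge t+2\zeta$;
\item \emph{misaligned} if $u_x>t+\zeta$ or $u_y<t-\zeta$.
\end{itemize}
The \emph{score} $S=S(A,t,\zeta)$ is the number of steep pairs minus the number of misaligned pairs.

\begin{proposition}\label{prop:steep}
We have $\E\exp\bigl(a\zeta^2S/2D\bigr)\le1$.
\end{proposition}
\begin{proof}
Let $\cF$ be given by Lemma~\ref{lem:equi} for the indicator of whichever of $A$ and $V\setminus A$ is finite. Take any family $(\xi^g)$, write $u^g$ for the local averages of $\xi^g$, and let $S^g$ be the score of $gA$ in $\xi^g$.

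For each unordered pair $x\approx y$, choose a maximal matching between the $g$ with $x\in gA$, $y\notin gA$ and the $g'$ with $y\in g'A$, $x\notin g'A$. The number of these indices left unmatched is $|\sum_g(\one_{gA}(x)-\one_{gA}(y))|$. By Lemma~\ref{lem:equi} and \eqref{eq:annulus}, we can arrange that the total over all pairs is at most $\gamma'|\cF|$, for any prescribed $\gamma'>0$. Each unmatched index contributes at most $1$ to $\sum_gS^g$.

A matched pair $(g,g')$ contributes at most $2$. Its contribution is positive only if one of the two boundary pairs is steep and the other is not misaligned. In that case $u^{g'}_x-u^g_x\ge\zeta$ and $u^g_y-u^{g'}_y\ge\zeta$, so that
\[
\zeta^2\le\sum_{z,z'}\pi_x(z)\pi_y(z')\,(\xi^{g'}_z-\xi^g_z)_+(\xi^g_{z'}-\xi^{g'}_{z'})_+.
\]
The last product is nonzero only if $\xi^g_z<\xi^g_{z'}$ and $\xi^{g'}_z>\xi^{g'}_{z'}$. For given $x,y,z,z'$, this happens for at most $\chi_{zz'}$ matched pairs. Moreover $\sum_{(x,y):x\approx y}\pi_x(z)\pi_y(z')\le\one[d(z,z')\le r]$, where the sum is over ordered pairs. Summing gives
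\[
\frac{\zeta^2}2\sum_gS^g\le\sum_{zz'\in E(G_r)}\chi_{zz'}+\frac{\zeta^2}2\gamma'|\cF|,
\]
and only finitely many edges are needed. Apply Lemma~\ref{lem:sort} and let $\gamma'\to0$.
\end{proof}

\subsection{Plateaux}
Let $U$ be a non-empty finite union of pixels. Put $\cE(\sigma)=\langle\sigma\one_U,P(\sigma\one_U)\rangle=2e_U(\sigma)/D$, and for $v:U\to[0,1]$ define
\[
L(v)=\log\E\exp\Bigl(a\langle v,\sigma\rangle-\frac a2\cE(\sigma)\Bigr).
\]
This is the change in free energy when the spread-out attraction inside $U$ is replaced by the field $av$.

\begin{lemma}\label{lem:linear}
For every $v:U\to[0,1]$ we have $L(v)\le\frac a2\|v\|_2^2+ab(U)+o(|U|)$.
\end{lemma}
\begin{proof}
Let $k=\lfloor\log r\rfloor$. Partition $U$ into at most $k$ non-empty sets $S_j$, on each of which $v$ varies by at most $1/k$. Put $t_j=\sum_{x\in S_j}\sigma_x$ and $T(\sigma)=\sum_jt_j^2/|S_j|$. Since $t_j^2/|S_j|\ge2ct_j-c^2|S_j|$ for every real $c$, we have
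\[
T(\sigma)\ge2\langle v,\sigma\rangle-\|v\|_2^2-4|U|/k.
\]
It therefore suffices to show that $\E e^{a(T-\cE)/2}\le e^{ab(U)+o(|U|)}$.

Record the sum of $\sigma$ over the intersection of each $S_j$ with each pixel. The number of possible records is at most
\[
(\beta_G(s_0)+1)^{k|U|/\beta_G(\lfloor s_0/2\rfloor)}=e^{o(|U|)}.
\]
We may thus fix one record, and bound $\E h$ for $h=\one_{\mathcal A}\,e^{a(T-\cE)/2}$, where $\mathcal A$ is the event that this record occurs. On $\mathcal A$ the numbers $t_j$ and $T$ are constant, as is the function $\psi_j=\sum_{x\in S_j}\sigma_xP(\bar x,\cdot)$. This function has sum $t_j$, and by \eqref{eq:delta},
\begin{equation}\label{eq:code}
\|P(\sigma\one_{S_j})-\psi_j\|_1\le\delta|S_j|.
\end{equation}

Apply Lemma~\ref{lem:equi} to all the functions $\one_{S_j}$ and $\psi_j$, obtaining $\Lambda$, $M$ and $\cF$. Take a family $(\xi^g)$ with $g^{-1}\xi^g\in\mathcal A$ for every $g$. Put $N^j=\sum_g\xi^g\one_{gS_j}$ and $N=\sum_jN^j$. Replacing each $\xi^g$ by $\xi^g\one_{gU}$ increases $\chi_{xy}$ by at most the number of $g$ for which $gU$ contains exactly one of $x,y$. Hence
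\begin{equation}\label{eq:gain}
\frac1D\sum_{xy}\chi_{xy}\ge\frac12\sum_{x,y}P(x,y)\min\{N_x,N_y\}-\frac12\sum_g\cE(g^{-1}\xi^g)-|\cF|\,b(U),
\end{equation}
where the sum on the left is over the edges meeting $\bigcup_ggU$.

Let $Y^j=\min\{N^j,M|S_j|\one_\Lambda\}$. Since $N^j\le\sum_g\one_{gS_j}$, we have $\|N^j-Y^j\|_1\le\gamma|\cF|$, and so $\|Y^j\|_1\ge(t_j-\gamma)|\cF|$. By \eqref{eq:code} and the choice of $\cF$,
\[
\|PY^j-Mt_j\one_\Lambda\|_1\le(\delta|S_j|+2\gamma)|\cF|.
\]
As $0\le Y^j\le M|S_j|\one_\Lambda$, it follows that
\begin{align*}
\sum_{x,y}P(x,y)\min\{N_x,N_y\}&\ge\sum_j\sum_{x,y}P(x,y)\min\{Y^j_x,Y^j_y\}\ge\sum_j\frac{\langle Y^j,PY^j\rangle}{M|S_j|}\\
&\ge|\cF|\sum_j\Bigl(\frac{t_j^2}{|S_j|}-\delta|S_j|-3\gamma\Bigr)\ge|\cF|\,(T-\delta|U|-3k\gamma).
\end{align*}
Insert this in \eqref{eq:gain}, apply Lemma~\ref{lem:sort}, and let $\gamma\to0$. We obtain $\E h\le e^{ab(U)+a\delta|U|/2}$, as required.
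\end{proof}

\begin{proposition}\label{prop:plateau}
Let $a>4$ and $\eps>0$. There are $\eta,c\in(0,1)$ such that the following holds for large $r$. If $\ell\in[m_-+\eps,m_+-\eps]$, and $U$ is a non-empty finite union of pixels with $b(U)\le\eta|U|$, then
\[
\mu\Bigl(\sum_{x\in U}|u_x-\ell|\le\eta|U|\Bigr)\le e^{-c|U|}.
\]
\end{proposition}
\begin{proof}
We identify constants with constant functions on $U$. Put $\Theta=\frac a2\ell^2|U|-L(\ell)$, and let $\mathrm{err}=ab(U)+o(|U|)$ be the error term in Lemma~\ref{lem:linear}. Let $\nu$ be the probability measure on $\{0,1\}^U$ proportional to $\mu|_U\exp(a\langle\ell,\sigma\rangle-\frac a2\cE)$. It is log-supermodular because $\mu$ is $a$-attractive. Let $v_x=\nu(\sigma_x=1)$.

We bound $\Theta$ from below in two ways. Jensen's inequality gives $L(v)\ge L(\ell)+a\langle v-\ell,v\rangle$. Together with Lemma~\ref{lem:linear}, this yields
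\begin{equation}\label{eq:theta1}
\Theta\ge\frac a2\|v-\ell\|_2^2-\mathrm{err}.
\end{equation}

Next let $m\in[0,1]$ and $\tau=a(m-\ell)$. The functions $e^{\tau\sigma_x}$ are all increasing or all decreasing, so the FKG inequality for $\nu$ gives
\begin{align*}
L(m)-L(\ell)&\ge\sum_{x\in U}\log\bigl(1+v_x(e^\tau-1)\bigr)\\
&\ge|U|\log\bigl(1+\ell(e^\tau-1)\bigr)-e^a\|v-\ell\|_1.
\end{align*}
Now $\log(1+\ell(e^\tau-1))\ge\tau m-I$, where $I=m\log\frac m\ell+(1-m)\log\frac{1-m}{1-\ell}$. Applying Lemma~\ref{lem:linear} to $m$, we find that
\[
\Theta\ge\Bigl(\frac a2(m-\ell)^2-I\Bigr)|U|-e^a\|v-\ell\|_1-\mathrm{err}.
\]
The bracket equals $\Phi(m)-\Phi(\ell)-\Phi'(\ell)(m-\ell)$. Choose $m\in\{m_-,m_+\}$ with $\Phi'(\ell)(m-\ell)\le0$. Then the bracket is at least $\Phi(m_+)-\Phi(\ell)$, which is bounded below by a positive constant depending on $a$ and $\eps$. Combining this with \eqref{eq:theta1} and Cauchy--Schwarz gives $\Theta\ge c_1|U|-\mathrm{err}$, where $c_1=c_1(a,\eps)>0$.

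Finally, put $\xi=(\sigma-\ell)\one_U$. Expanding $\cE$ shows that
\[
a\langle\ell,\sigma\rangle-\frac a2\cE(\sigma)\ge\frac a2\ell^2|U|-\frac a2\langle\xi,P\xi\rangle-2ab(U).
\]
For $x\in U$, \eqref{eq:smooth} gives $|P\xi(x)|\le P(|u-\ell|\one_U)(x)+2P(x,V\setminus U)+o(1)$. On the event in the statement we therefore have $\langle\xi,P\xi\rangle\le(3\eta+o(1))|U|$. By Markov's inequality, that event has probability at most $\exp(-\Theta+(4a\eta+o(1))|U|)$. It remains to take $\eta$ small compared with $c_1/a$.
\end{proof}

\section{The case of attractive measures}\label{sec:peierls}
Fix $a>4$ and $\eps>0$. Let $\mu$ be invariant and $a$-attractive at scale $r$, and let $\ell\in[m_-+\eps,m_+-\eps]$. Give each vertex the \emph{label} $f(x)=\one[u_x\le\ell]$. An \emph{interface vertex} is one that has a neighbour in $G$ with the other label.

For use in Section~\ref{sec:rc} we allow an extra random set $\cT\subset V$, which may be empty. We assume that $(\sigma,\cT)$ has an invariant law, and that for some fixed $c_0>0$,
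\begin{equation}\label{eq:thin}
\Prob(X\subset\cT)\le\exp(-c_0|X|\log^2r)
\end{equation}
whenever $X$ is \emph{separated}, meaning that its points are at pairwise distances greater than $10R$. A \emph{seed} is an interface vertex or an element of $\cT$. Let $\cB$ be the set of vertices within distance $R$ of a seed. It shields $f$. If $o\in\cB$, write $K_o$ for its component.

\begin{proposition}\label{prop:peierls}
There is $c>0$ such that, for large $r$ and all $n\ge0$,
\[
\Prob(o\in\cB,\ \diam K_o\ge n)\le\exp\bigl(-c(n+\log^2r)\bigr).
\]
\end{proposition}
\begin{proof}
Proposition~\ref{prop:steep} applies only to finite or cofinite sets, so infinite components have to be cut off. We treat two situations together.
\begin{enumerate}[label=(\Alph*)]
\item $\Omega=V$, and we work on the event that $o\in\cB$ and $K=K_o$ is finite.
\item $\Omega$ is a ball together with the finite components in $G$ of its complement, and $K$ is the component of $\cB\cup B(V\setminus\Omega,R)$ that contains $V\setminus\Omega$.
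\end{enumerate}
Let $\Sigma$ be the set of vertices within distance $50R$ of both $\Omega$ and $V\setminus\Omega$; it is empty in (A). Let $X$ be a maximal separated set of seeds in $(K\cap\Omega)\setminus\Sigma$, chosen by some fixed rule. We claim that for $n\ge1$,
\begin{equation}\label{eq:claim}
\Prob(|X|=n)\le\exp(C_r|\Sigma|-cn\log^2r).
\end{equation}

\emph{The claim implies the proposition.}
In (B) it gives $\E|X|\le C_r(|\Sigma|+1)$. By \eqref{eq:annulus}, $|\Sigma|/|\Omega|\to0$ as the ball grows with $r$ fixed. Every seed in $\Omega\setminus\Sigma$ that lies in an infinite component of $\cB$ belongs to $K$, so there are at most $\beta_G(10R)|X|$ such seeds. By invariance, $\cB$ almost surely has no infinite component. In (A) we have $K\subset B(X,11R)$ and $|X|\ge1$, so $\diam K\le C|X|\log^2r$. The proposition follows by summing \eqref{eq:claim}.

\emph{Step 1: counting the sets $X$.}
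Since $K$ is connected, every point of $X$ is joined to $\{o\}\cup\Sigma$ by a chain of points of $X$ with steps of length at most $24R$. Counting the resulting rooted forests shows that there are at most $e^{|\Sigma|+1}(e\beta_G(24R))^n\le e^{|\Sigma|}r^{Cn}$ possibilities for $X$. This is negligible in \eqref{eq:claim}, so we fix $X$. By \eqref{eq:thin}, the probability that at least half of its points lie in $\cT$ is at most $2^n\exp(-\frac12c_0n\log^2r)$. We may therefore assume that at least $n/2$ of them are interface vertices.

\emph{Step 2: choosing a band.}
Let $\eta$ be as in Proposition~\ref{prop:plateau}, and put $k=\lfloor\log r\rfloor$ and $\zeta=\eta/4k$. By \eqref{eq:smooth}, $|u_x-u_y|\le\zeta$ whenever $d(x,y)\le s_0$. Let $I$ be the set of interface vertices in $(K\cap\Omega)\setminus\Sigma$. For $1\le i\le k$ define
\[
W_i=\{y:d(y,I)\le3ri,\ |u_y-\ell|\le4\zeta i\}.
\]
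An interface vertex $x$ has $|u_x-\ell|\le\zeta$, so $W_1$ contains $B(x,s_0)$ for each $x\in X\cap I$. Also $W_k\subset B(X,11R)$. Thus
\[
|W_1|\ge n\beta_G(s_0)/2\qquad\text{and}\qquad|W_k|\le(\log r)^C|W_1|.
\]
Since $(1+\eta/20)^{k/2}$ exceeds any fixed power of $\log r$, there is an $i$ with $2\le i\le k-1$ such that
\begin{equation}\label{eq:pigeon}
|W_{i+1}\setminus W_{i-1}|\le\frac\eta{20}|W_{i-1}|.
\end{equation}
Let $U=W_i^\square$. Then $W_{i-1}\subset U\subset W_{i+1}$, and in particular $|u-\ell|\le\eta$ on $U$.

\emph{Step 3: the case $b(U)\le\eta|U|$.}
Given $X$, there are at most $\exp(n(\log r)^C)$ possibilities for $U$, since it is a union of pixels in $B(X,12R)$. By Proposition~\ref{prop:plateau}, this case has probability at most
\[
\exp\bigl(n(\log r)^C-cn\beta_G(s_0)\bigr).
\]
As $\beta_G(s_0)\ge r^2(\log r)^{-C}$, this is much smaller than we need.

\emph{Step 4: the case $b(U)>\eta|U|$.}
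More than $\eta D|W_{i-1}|$ edges leave $U$. Discard those with an end in $W_{i+1}\setminus W_{i-1}$, and those of length greater than $r-2s$. By \eqref{eq:pigeon}, there remain at least $\frac34\eta D|W_{i-1}|$ pairs $x\approx y$ with $x\in W_{i-1}$ and $y\notin W_{i+1}$. For each of them $d(y,I)\le3ri$, so $|u_y-\ell|>4\zeta(i+1)$.

Suppose first that $u_y>\ell$ for at least half of these pairs. The set $\cB\cup B(V\setminus\Omega,R)$ shields $f\one_\Omega$. Let $A_0$ be the finite or cofinite set that Lemma~\ref{lem:cut} associates with $f\one_\Omega$ and $K$. It agrees with $\{u\le\ell\}$ on $K\cap\Omega$, which contains $B(I,R)$. Put
\[
A=(A_0\cup W_i)^\square,\qquad t=\ell+4\zeta i.
\]
Each pair above with $u_y>\ell$ is a steep boundary pair of $A$. Indeed, $x\in U\subset A$ and $u_x\le t-4\zeta$, while $u_y>t+4\zeta$ and hence $\bar y\notin A_0\cup W_i$. There are therefore at least $\frac38\eta D|W_{i-1}|$ steep pairs.

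Now let $(x,y)$ be any boundary pair of $A$, so that $d(\bar x,\bar y)\le r$. Either $\bar x\in W_i$, or $\bar x\bar y$ is a boundary edge of $A_0$. In the latter case this edge lies within distance $r$ of $I$ or of $\Sigma$. Apart from at most $C_r|\Sigma|$ pairs, which lie within $3r$ of $\Sigma$, we thus have $\bar x,\bar y\in B(I,3ri+r)$. It follows that $u_{\bar x}\le t$ and $u_{\bar y}>\ell$.

If such a pair is misaligned, then $u_y<t-\zeta$ and so $u_{\bar y}\in(\ell,t)$. Since $\bar y\notin W_i$, we must have $d(\bar y,I)>3ri$, and hence $y\in W_{i+1}\setminus W_{i-1}$. By \eqref{eq:pigeon}, there are at most $\frac\eta{20}D|W_{i-1}|+C_r|\Sigma|$ misaligned pairs. Consequently
\begin{equation}\label{eq:score}
S(A,t,\zeta)\ge\frac\eta8\,Dn\beta_G(s_0)-C_r|\Sigma|.
\end{equation}

If instead $u_y<\ell$ for at least half of the pairs, take $A=(A_0\setminus W_i)^\square$ and $t=\ell-4\zeta i$. The same argument, with the roles of $A$ and its complement exchanged, again gives \eqref{eq:score}.

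In both cases $A$ is a union of pixels, and all its boundary edges in $G$ lie in $B(X,12R)\cup B(\Sigma,3r)$. As $G$ is connected, $A$ is determined by its intersection with that set. Given $X$, there are thus at most $\exp(n(\log r)^C+C_r|\Sigma|)$ possibilities for $(A,t)$. For each of them, Proposition~\ref{prop:steep} and Markov's inequality show that \eqref{eq:score} has probability at most $\exp(C_r|\Sigma|-c\zeta^2n\beta_G(s_0))$. Since $\zeta^2\beta_G(s_0)\ge r^2(\log r)^{-C}$, this proves \eqref{eq:claim}.
\end{proof}

\begin{corollary}\label{cor:dichotomy}
The hypotheses of Lemma~\ref{lem:fill} hold almost surely, and for all $n\ge0$,
\begin{equation}\label{eq:covered}
\Prob\bigl(o\in\hat K\text{ for some component $K$ of $\cB$ with }\diam K\ge n\bigr)\le\exp\bigl(-c(n+\log^2r)\bigr).
\end{equation}
If $\mu$ is ergodic then exactly one of the following holds.
\begin{itemize}
\item The \emph{dilute} case: $\mu(u_o\le\ell)=1-o(1)$, and almost surely every vertex with $u_x>\ell$ is covered.
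\item The \emph{dense} case: $\mu(u_o>\ell)=1-o(1)$, and almost surely every vertex with $u_x\le\ell$ is covered.
\end{itemize}
\end{corollary}
\begin{proof}
Fix a bi-infinite geodesic $(z_j)$ of $G_r$ with $z_0=o$. If $o\in\hat K$ then $z_j\in K$ for some $0\le j\le\diam K$. By invariance, the expected number of components as in \eqref{eq:covered} is at most
\[
\sum_{j\ge0}\Prob\bigl(o\in\cB,\ \diam K_o\ge\max\{j,n\}\bigr).
\]
The first assertions now follow from Proposition~\ref{prop:peierls}.

When $\cT$ is empty, the common label of the uncovered vertices is an invariant function of $\sigma$, and so is almost surely constant. Together with \eqref{eq:covered} for $n=0$, this gives the dichotomy. Adding the seeds $\cT$ only enlarges the set of covered vertices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
We may assume that $\eps$ is small, and we use the results above with $\eps/4$ in place of $\eps$.

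Suppose that $\ell=\E\sigma_o=\E u_o$ lies in $[m_-+\eps/4,m_+-\eps/4]$. By Corollary~\ref{cor:dichotomy}, one of $\E(u_o-\ell)_+$ and $\E(\ell-u_o)_+$ is $o(1)$. These two quantities are equal, so $\E|u_o-\ell|=o(1)$. The set $U=B(o,R)^\square$ has $b(U)=o(|U|)$ by \eqref{eq:annulus}. Hence $\sum_{x\in U}|u_x-\ell|\le\eta|U|$ with probability $1-o(1)$, which contradicts Proposition~\ref{prop:plateau}.

Suppose next that $\E\sigma_o<m_-+\eps/4$. The dense case is then impossible at level $\ell=m_-+\eps/2$, so $\E(u_o-m_-)_+\le\eps/2+o(1)$. By \eqref{eq:smooth} and Jensen's inequality, $\E(\rho_o-m_-)_+\le\eps$. The case $\E\sigma_o>m_+-\eps/4$ is symmetric.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gas}]
By Section~\ref{sec:maximal}, the Gibbs state $\mu_h$ with all-occupied boundary conditions is invariant, ergodic and $a$-attractive. Its density is non-decreasing in $h$, with limits $0$ and $1$. By Theorem~\ref{thm:gap}, the density jumps over $(m_-+\eps,m_+-\eps)$ at some $h$. Weak limits of $\mu_{h'}$ as $h'\uparrow h$ and as $h'\downarrow h$ are the required Gibbs states.
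\end{proof}

\section{The random-cluster model}\label{sec:rc}
We now take $\Gamma=\Aut(G)$, and write
\[
w=\frac p{1-p},\qquad J=\log(1+w),\qquad\lambda=JD,\qquad Q=q-1.
\]
Thus $p\le\lambda/D$, and $p\sim\lambda/\beta_G(r)$ when $\lambda$ is bounded.

For finite $\Lambda$, the wired measure $\phi^1_{\Lambda,p}$ gives a set $\omega$ of edges meeting $\Lambda$ a weight $w^{|\omega|}q^{k(\omega)}$, where $k(\omega)$ counts the clusters contained in $\Lambda$. The free measure is defined in the same way on the edges inside $\Lambda$. We use the following standard facts \cite[Chapters 3--5]{Gri}; see \cite{HJL} for general graphs.
\begin{itemize}
\item As $\Lambda\uparrow V$, the wired measures decrease to $\phi^1_p$ and the free measures increase to $\phi^0_p$. Both limits are increasing in $p$, and $\phi^0_p\le\phi^1_p$.
\item The map $p\mapsto\phi^0_p$ is left-continuous, and $p\mapsto\phi^1_p$ is right-continuous.
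\item If $\theta(p)=0$ then $\phi^0_p=\phi^1_p$.
\item The measure $\phi^1_p$ dominates Bernoulli percolation with parameter $p/(p+q(1-p))$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $q\le2$]
If $\lambda>q$ is fixed, then $\theta>0$ for large $r$ by the last fact and \eqref{eq:ST}.

For the converse, work under $\phi^1_{\Lambda,p}$ and condition on the edges not containing $o$. Suppose that they join $n$ neighbours of $o$ to $V\setminus\Lambda$. Then $o$ is joined to $V\setminus\Lambda$ with conditional probability
\[
\frac{e^{Jn}-1}{e^{Jn}-1+q}\le\frac2q\tanh\frac{Jn}2\le\frac{Jn}q.
\]
Taking expectations and letting $\Lambda\uparrow V$ gives $\theta\le\lambda\theta/q$. Hence $\theta=0$ when $\lambda<q$.
\end{proof}

For the rest of the paper $q>2$. Given $\omega\sim\phi^1_p$, colour the infinite clusters red. Colour each finite cluster red with probability $1/q$, independently, and blue otherwise. Let $\sigma$ be the indicator of the red vertices and $\mu_p$ its law, so that
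\begin{equation}\label{eq:density}
\E\sigma_o=\frac1q+\frac Qq\,\theta(p).
\end{equation}
Put $a(\lambda)=\lambda q/Q$ and $\lambda_c=\lambda_c(q)$, and define $F_\lambda:[0,1]\to(0,1)$ by
\[
\log\frac{F_\lambda(t)}{1-F_\lambda(t)}=a(\lambda)\Bigl(t-\frac12\Bigr)+\Bigl(\frac\lambda{\lambda_c}-1\Bigr)\log Q.
\]
The inequalities $2\frac{Q-1}{Q+1}<\log Q<\frac12(Q-Q^{-1})$ show that $a(\lambda_c)>4$ and $\lambda_c<q$. For $a=a(\lambda_c)$, direct substitution gives
\begin{equation}\label{eq:mpm}
m_-=1/q,\qquad m_+=Q/q.
\end{equation}

\begin{lemma}\label{lem:red}
The measure $\mu_p$ is invariant, ergodic and $a(\lambda)$-attractive at scale $r$, and
\begin{equation}\label{eq:sub}
\E\rho_o\le\E F_\lambda(\rho_o).
\end{equation}
Given $\sigma$, the edges between red vertices are open independently with probability $p$.
\end{lemma}
\begin{proof}
Perform the same colouring under $\phi^1_{\Lambda,p}$, with $V\setminus\Lambda$ and the clusters meeting it coloured red. Under a monotone coupling, the coloured configurations converge to the one above as $\Lambda\uparrow V$. In the joint weight, a red cluster carries a factor $1$ and a blue cluster a factor $Q$. This gives the last assertion.

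For $T\subset\Lambda$, let $E(T)$ be the set of edges inside $T$. Exactly $D|T|-|E(T)|$ edges meet $T$. Summing over $\omega$, we see that the probability that $T$ is the blue set is proportional to
\begin{equation}\label{eq:weight}
(Qe^{-\lambda})^{|T|}\,\bigl((1+w)(1+w/Q)\bigr)^{|E(T)|}\,Z(T),\qquad Z(T)=\E\,Q^{\mathrm{cyc}(\omega'\cap E(T))}.
\end{equation}
Here $\omega'$ is Bernoulli percolation in $\Lambda$ with odds $w/Q$, and $\mathrm{cyc}$ is the dimension of the cycle space.

The function $\mathrm{cyc}$ is increasing and supermodular, and $Q\ge1$. Hence $Q^{\mathrm{cyc}(\omega'\cap E(T))}$ is log-supermodular in the pair $(\omega',T)$, and so $Z$ is increasing and log-supermodular. By concavity $1+w/Q\ge e^{J/Q}$, so that
\[
(1+w)(1+w/Q)\ge e^{a(\lambda)/D}.
\]
Passing from $T$ to its complement preserves log-supermodularity, and $|E(T)|$ differs from $e_\Lambda(\sigma)$ by an affine function of $\sigma$. Section~\ref{sec:maximal} therefore applies, and gives the first assertion.

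Finally, $o$ has $D(1-\rho_o)$ blue neighbours. As $Z$ is increasing, \eqref{eq:weight} shows that the conditional odds of $o$ being blue, given the other colours, are at least $Q\exp(-\lambda+a(\lambda)(1-\rho_o))$. Equivalently, $o$ is red with conditional probability at most $F_\lambda(\rho_o)$. Take expectations, let $\Lambda\uparrow V$, and use $\E\sigma_o=\E\rho_o$.
\end{proof}

Since $\lambda_c<q$, we can fix $\ell$ with $1/q<\ell<\min\{\frac12,1/\lambda_c\}$. By \eqref{eq:mpm}, we can then fix $\lambda_1<\lambda_c<\lambda_2$, as close to $\lambda_c$ as we wish, such that
\[
a(\lambda_1)>4,\qquad m_-(a(\lambda_1))<\ell,\qquad\lambda_2\ell<1.
\]
Let $p_1<p_2$ be the corresponding edge parameters. For every $p\in[p_1,p_2]$ the measure $\mu_p$ is $a(\lambda_1)$-attractive. By Corollary~\ref{cor:dichotomy} it is either dilute or dense at level $\ell$, once $r$ is large independently of $p$.

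\begin{lemma}\label{lem:dilute}
For large $r$ there are $C,c>0$ with the following property. If $p\in[p_1,p_2]$ and $\mu_p$ is dilute, then $\phi^1_p(o\leftrightarrow V\setminus B(o,nr))\le Ce^{-cn}$ for all $n\ge1$. In particular, $\theta(p)=0$.
\end{lemma}
\begin{proof}
Let $j=\lfloor R/4r\rfloor$. Call $x$ \emph{long} if it is the start of an open self-avoiding path of $j$ edges with all its vertices red. Let $\cT$ be the set of long vertices $x$ such that $u\le\ell$ throughout $B(x,R)$.

Condition on $\sigma$. If $u\le\ell$ on $B(x,R)$, then by \eqref{eq:smooth} each vertex of $B(x,R/2)$ has at most $(\ell+o(1))D$ red neighbours. By Lemma~\ref{lem:red} and a union bound over paths, $x$ is long with conditional probability at most $(\lambda_2\ell+o(1))^j$. These events are conditionally independent for the points of a separated set, so \eqref{eq:thin} holds.

Every long vertex $x$ is covered. If $u_x>\ell$, this is because $\mu_p$ is dilute. If $u_x\le\ell$, then either $x\in\cT$ or $B(x,R)$ contains an interface vertex, and in both cases $x\in\cB$.

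Suppose that $o$ is red and is joined to $V\setminus B(o,(n+j)r)$ by an open self-avoiding path. Up to and including its first exit from $B(o,nr)$, this path consists of long vertices. By Lemma~\ref{lem:fill}, that part of the path lies in a single set $\hat K$, so $\diam K\ge n/3$. Given $\omega$, the vertex $o$ is red with probability at least $1/q$. The result now follows from \eqref{eq:covered}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $q>2$]
Throughout, $r$ is large.

\emph{The measure $\mu_{p_2}$ is dense.}
By \eqref{eq:mpm} we have $m_-(a(\lambda_2))<1/q<m_+(a(\lambda_2))$. Theorem~\ref{thm:gap}, with $a=a(\lambda_2)$ and $\eps$ small, therefore gives $\E\sigma_o\ne1/q$. By \eqref{eq:density} we have $\theta(p_2)>0$, so $\mu_{p_2}$ is dense by Lemma~\ref{lem:dilute}.

\emph{The measure $\mu_{p_1}$ is dilute.}
Let $m_\pm=m_\pm(a(\lambda_1))$. Since $\lambda_1<\lambda_c$, there is $c>0$ such that $t-F_{\lambda_1}(t)\ge c$ on $[m_+,1]$. Hence $t-F_{\lambda_1}(t)\ge c-C(m_+-t)_+$ on $[0,1]$, and \eqref{eq:sub} gives $\E(m_+-\rho_o)_+\ge c/C$. For small $\eps$, Theorem~\ref{thm:gap} then gives $\E\sigma_o\le m_-+\eps<\ell$, which rules out the dense case.

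\emph{The measure $\mu_{p_c}$ is dense.}
Let $p_*$ be the infimum of those $p\in[p_1,p_2]$ for which $\mu_p$ is dense. By Lemma~\ref{lem:dilute} and monotonicity, $\theta(p)=0$ for all $p<p_*$.

Suppose that $\theta(p_*)=0$. Then $\phi^0_{p_*}=\phi^1_{p_*}$, so the one-sided continuity of the two measures shows that $\phi^1_p\to\phi^1_{p_*}$ as $p\to p_*$ from either side. All clusters of $\phi^1_{p_*}$ are finite, so $\mu_p\to\mu_{p_*}$ as well. Thus $p\mapsto\mu_p(u_o\le\ell)$ is continuous at $p_*$. However, every neighbourhood of $p_*$ contains both a dilute and a dense parameter, at which this function is $1-o(1)$ and $o(1)$ respectively. This is a contradiction.

Hence $\theta(p_*)>0$. It follows that $p_c=p_*$, and that $\mu_{p_c}$ is dense by Lemma~\ref{lem:dilute}. In particular $p_1<p_c\le p_2$. As $\lambda_1$ and $\lambda_2$ can be taken arbitrarily close to $\lambda_c$, this proves \eqref{eq:pc}.

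\emph{The size of the jump.}
At $p_c$ we have $\E\sigma_o\ge\ell-o(1)$. Theorem~\ref{thm:gap} with $a=a(\lambda_1)$ therefore gives $\E(m_+(a(\lambda_1))-\rho_o)_+=o(1)$. Letting $\lambda_1\to\lambda_c$ and using \eqref{eq:mpm}, we obtain $\E(Q/q-\rho_o)_+=o(1)$.

The function $t-F_{\lambda_c}(t)$ is strictly convex on $[\frac12,1]$, and vanishes at $\frac12$ and $Q/q$. On $[0,1]$ it is thus at least $c(t-Q/q)_+-C(Q/q-t)_+$. By \eqref{eq:sub} and \eqref{eq:pc}, we also have $\E(\rho_o-Q/q)_+=o(1)$. Hence $\E\sigma_o=Q/q+o(1)$, and (i) follows from \eqref{eq:density}.

\emph{The free measure.}
For $p\in[p_1,p_c)$ the measure $\mu_p$ is dilute. The bound in Lemma~\ref{lem:dilute} is uniform in $p$, concerns an increasing local event, and also holds for $\phi^0_p\le\phi^1_p$. Letting $p\uparrow p_c$ and using the left-continuity of $\phi^0_p$ gives (ii).
\end{proof}

\begin{thebibliography}{99}\footnotesize
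\bibitem{AK} R.~Aharoni and U.~Keich. A generalization of the Ahlswede--Daykin inequality. \emph{Discrete Math.}, 152:1--12, 1996.
\bibitem{AD} R.~Ahlswede and D.~E. Daykin. An inequality for the weights of two families of sets, their unions and intersections. \emph{Z. Wahrsch. Verw. Gebiete}, 43:183--185, 1978.
\bibitem{BBC} F.~Bencs, M.~Borb\'enyi, and P.~Csikv\'ari. Random cluster model on regular graphs. \emph{Comm. Math. Phys.}, 399:203--248, 2023.
\bibitem{Bis} M.~Biskup. Reflection positivity of the random-cluster measure invalidated for noninteger $q$. \emph{J. Stat. Phys.}, 92:369--375, 1998.
\bibitem{BC} M.~Biskup and L.~Chayes. Rigorous analysis of discontinuous phase transitions via mean-field bounds. \emph{Comm. Math. Phys.}, 238:53--93, 2003.
\bibitem{BCC} M.~Biskup, L.~Chayes, and N.~Crawford. Mean-field driven first-order phase transitions in systems with long-range interactions. \emph{J. Stat. Phys.}, 122:1139--1193, 2006.
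\bibitem{BGJ} B.~Bollob\'as, G.~Grimmett, and S.~Janson. The random-cluster model on the complete graph. \emph{Probab. Theory Related Fields}, 104:283--317, 1996.
\bibitem{BJR} B.~Bollob\'as, S.~Janson, and O.~Riordan. Spread-out percolation in $\R^d$. \emph{Random Structures Algorithms}, 31:239--246, 2007.
\bibitem{BZ} A.~Bovier and M.~Zahradn\'ik. The low-temperature phase of Kac--Ising models. \emph{J. Stat. Phys.}, 87:311--332, 1997.
\bibitem{CP} M.~Cassandro and E.~Presutti. Phase transitions in Ising systems with long but finite range interactions. \emph{Markov Process. Related Fields}, 2:241--262, 1996.
\bibitem{DGHMT} H.~Duminil-Copin, M.~Gagnebin, M.~Harel, I.~Manolescu, and V.~Tassion. Discontinuity of the phase transition for the planar random-cluster and Potts models with $q>4$. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 54:1363--1413, 2021.
\bibitem{DST} H.~Duminil-Copin, V.~Sidoravicius, and V.~Tassion. Continuity of the phase transition for planar random-cluster and Potts models with $1\le q\le4$. \emph{Comm. Math. Phys.}, 349:47--107, 2017.
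\bibitem{EH} P.~Easo and T.~Hutchcroft. The critical percolation probability is local. arXiv:2310.10983, 2023.
\bibitem{FKG} C.~M. Fortuin, P.~W. Kasteleyn, and J.~Ginibre. Correlation inequalities on some partially ordered sets. \emph{Comm. Math. Phys.}, 22:89--103, 1971.
\bibitem{GM} T.~Gobron and I.~Merola. First-order phase transition in Potts models with finite-range interactions. \emph{J. Stat. Phys.}, 126:507--583, 2007.
\bibitem{Gri} G.~Grimmett. \emph{The Random-Cluster Model}. Springer, 2006.
\bibitem{Gro} M.~Gromov. Groups of polynomial growth and expanding maps. \emph{Publ. Math. IH\'ES}, 53:53--73, 1981.
\bibitem{Hag} O.~H\"aggstr\"om. Positive correlations in the fuzzy Potts model. \emph{Ann. Appl. Probab.}, 9:1149--1159, 1999.
\bibitem{HJL} O.~H\"aggstr\"om, J.~Jonasson, and R.~Lyons. Explicit isoperimetric constants and phase transitions in the random-cluster model. \emph{Ann. Probab.}, 30:443--473, 2002.
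\bibitem{HST} I.~Hartarsky, F.~Severo, and A.~Teixeira. Weighted isoperimetry implies percolation. arXiv:2609.07768, 2026.
\bibitem{KeS} H.~Kesten and R.~H. Schonmann. Behavior in large dimensions of the Potts and Heisenberg models. \emph{Rev. Math. Phys.}, 1:147--182, 1989.
\bibitem{KoS} R.~Koteck\'y and S.~B. Shlosman. First-order phase transitions in large entropy lattice models. \emph{Comm. Math. Phys.}, 83:493--515, 1982.
\bibitem{LMMRS} L.~Laanait, A.~Messager, S.~Miracle-Sol\'e, J.~Ruiz, and S.~Shlosman. Interfaces in the Potts model I: Pirogov--Sinai theory of the Fortuin--Kasteleyn representation. \emph{Comm. Math. Phys.}, 140:81--91, 1991.
\bibitem{LMP} J.~L. Lebowitz, A.~Mazel, and E.~Presutti. Liquid--vapor phase transitions for systems with finite-range interactions. \emph{J. Stat. Phys.}, 94:955--1025, 1999.
\bibitem{LP} J.~L. Lebowitz and O.~Penrose. Rigorous treatment of the van der Waals--Maxwell theory of the liquid--vapor transition. \emph{J. Math. Phys.}, 7:98--113, 1966.
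\bibitem{Pen} M.~D. Penrose. On the spread-out limit for bond and continuum percolation. \emph{Ann. Appl. Probab.}, 3:253--276, 1993.
\bibitem{RS} Y.~Rinott and M.~Saks. Correlation inequalities and a conjecture for permanents. \emph{Combinatorica}, 13:269--277, 1993.
\bibitem{Ruo} N.~Ruozzi. The Bethe partition function of log-supermodular graphical models. In \emph{Advances in Neural Information Processing Systems 25}, 2012.
\bibitem{SW} P.~M. Soardi and W.~Woess. Amenability, unimodularity, and the spectral radius of random walks on infinite graphs. \emph{Math. Z.}, 205:471--486, 1990.
\bibitem{ST} P.~Spanos and M.~Tointon. Spread-out percolation on transitive graphs of polynomial growth. arXiv preprint, 2024.
\bibitem{Tes} R.~Tessera. Volume of spheres in doubling metric measured spaces and in groups of polynomial growth. \emph{Bull. Soc. Math. France}, 135:47--64, 2007.
\bibitem{Tim} \'A.~Tim\'ar. Boundary-connectivity via graph theory. \emph{Proc. Amer. Math. Soc.}, 141:475--480, 2013.
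\bibitem{Tro} V.~I. Trofimov. Graphs with polynomial growth. \emph{Math. USSR-Sb.}, 51:405--417, 1985.
\end{thebibliography}

\end{document}
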